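\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,latexsym}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\eproof}{\hfill$\Box$\par\vskip 10pt}
\newcommand{\R}{{\mathbb R}}

\title{A nonlinear Holmgren theorem and quantitative uniqueness for general elliptic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that unique continuation for an elliptic system with
analytic coefficients survives every perturbation that is
superlinear by a fixed power, including perturbations of top order.
No condition is placed on the order, the size or the complex
characteristics of the system. A nontrivial solution cannot vanish
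on a set of positive measure, and it cannot decay faster than
$\exp(-|x|^{-K})$ at a point. This gives a Holmgren theorem for
nonlinear elliptic systems with $C^{1,\alpha}$ nonlinearities, such
as anisotropic nonlinear elasticity. We also obtain strong unique
continuation for all superlinear Lane--Emden systems. The proof
iterates a three-sphere inequality with an almost optimal exponent,
which comes from a Carleman estimate whose phase depends on the
frequency. Examples show that the hypothesis and the form of the
decay bound are close to optimal.
\end{abstract}

\section{Introduction}\label{sec1}

Let $\Omega\subset\R^n$, $n\ge2$, be a domain with $0\in\Omega$, and
let
$$
P(x,D)=\sum_{|\beta|\le m}A_\beta(x)D^\beta,\qquad
D_j=\partial/\partial x_j,\quad m\ge1,
$$
where the $A_\beta$ are complex matrices with $N$ columns, real
analytic in $\Omega$. We call $P$ an \emph{analytic elliptic system}
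if $\sum_{|\beta|=m}A_\beta(x)\xi^\beta$ is injective for all
$x\in\Omega$ and $\xi\in\R^n\setminus\{0\}$. Overdetermined systems
are thus allowed. Writing $J^mu=(D^\beta u)_{|\beta|\le m}$, we
study the solutions $u\in C^m(\Omega)$ of
\begin{equation}\label{1.1}
|P(x,D)u|\le C_0|J^mu|^{1+\alpha}\quad\text{in}\quad\Omega,
\end{equation}
where $\alpha>0$ and $C_0$ is locally bounded. This inequality holds
for the difference of two solutions of a nonlinear system
$F(x,J^mv)=0$, if $F$ is $C^{1,\alpha}$ in the jet and $P$ is the
linearization at one of them. Unique continuation for \eqref{1.1} is
therefore a nonlinear version of Holmgren's theorem. A model
question is whether an equilibrium deformation of a homogeneous
anisotropic elastic body must be affine if it is affine in a part of
the body.

If $F$ is analytic and elliptic, then its solutions are analytic
\cite{mo} and the question is trivial. For a nonanalytic $F$, even a
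smooth one, the usual approach is to view the difference of two
solutions as a solution of a linear system with nonanalytic
coefficients. This cannot work in general, because Pli\'s \cite{pl}
constructed smooth linear elliptic equations without unique
continuation. The positive linear results, from Calder\'on's theorem
\cite{ca} to the work \cite{hlns} on second order systems, impose
structural conditions on the characteristic roots. The example of
Pli\'s also shows that some assumption on the linearization, here
its analyticity, is unavoidable.

Let us review what is known for nonlinear equations. M\'etivier
\cite{me} showed that Holmgren's theorem fails for general analytic
nonlinear systems. Laurent and Loyola \cite{ll} remark that they
know of no nonlinear Holmgren theorem, even for a restricted class
of operators, except for scalar equations of first order (see
\cite{bgt}). Armstrong and Silvestre \cite{as} proved strong unique
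continuation for scalar second order fully nonlinear elliptic
equations when $F$ is $C^{1,1}$ near the origin. The result closest
to ours is due to Rosay \cite{ro}. He proved unique continuation
from open sets for the planar inequality $|\bar\partial u|\le
C|u|^{1/2}|\partial u|$, and he explained why his Carleman argument
stops at the exponent $1/2$. Finally, Moreira dos Santos, Nornberg
and Soave \cite{mns} obtained unique continuation principles for
some superlinear systems of Lane--Emden type, with applications to
radial solutions. The principal parts in \cite{as}, \cite{ro} and
\cite{mns} are special. We know of no earlier result for \eqref{1.1}
with a general $P$, even one with constant coefficients.

Our method starts from an idea of Lin, Nakamura and Wang \cite{lnw},
who studied linear second order inequalities with critically
singular coefficients. They apply a three-sphere inequality
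recursively to obtain a rough bound on the decay of the solution.
This bound then selects a scale and a parameter at which a Carleman
estimate with a polynomial weight can be closed. We also argue by
recursion, but our spheres are those on which the size of $u$ equals
$\exp(-\kappa^k)$, where $\kappa=\sqrt{1+\alpha}$. The right side of
\eqref{1.1} on one sphere is then about as small as $u$ is two
spheres further in. The recursion prevents the spheres from
accumulating, provided that the exponent in the three-sphere
inequality is close to the one in Hadamard's three circle theorem.
So the main linear task is to reach this exponent for an arbitrary
analytic elliptic system.

The recursion only involves logarithms of sizes, so different
unknowns may carry different homogeneities. Let $P_1,\dots,P_L$ be
analytic elliptic systems of orders $m_1,\dots,m_L$, and let
$\gamma_1,\dots,\gamma_L>0$. For $u=(u_1,\dots,u_L)$ with vector
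valued $u_j\in C^{m_j}(\Omega)$, we consider
\begin{equation}\label{1.2}
\max_j|P_ju_j|^{\gamma_j}\le C_0W^{1+\alpha}\quad\text{in}\quad\Omega,
\qquad W=\max_j|J^{m_j}u_j|^{\gamma_j}.
\end{equation}
The case $L=1$, $\gamma_1=1$ is \eqref{1.1}. We put
$$
U=\max_j|u_j|^{\gamma_j},\qquad M(r)=\max_{|x|\le r}U(x),
$$
and we say that $u$ vanishes to infinite order at $0$ if
$M(r)=O(r^k)$ for every $k$. Fix a ball $B_{R_0}=\{|x|<R_0\}$ whose
closure lies in $\Omega$. Our first result is linear.

\begin{theorem}\label{thm1.1}
Let $P$ be an analytic elliptic system and let $0<\varepsilon<1$.
There are $h_0,C>0$, depending only on $P$, $R_0$ and $\varepsilon$,
with the following property. Suppose that $0<r_1<r_2<r_3\le R_0$,
$\log(r_3/r_1)\le h_0$, and
$$
\theta:=\frac{\log(r_3/r_2)}{\log(r_3/r_1)}-\varepsilon>0.
$$
Then every $v\in C^m(\overline B_{r_3})$ satisfies, with
$F=\|Pv\|_{L^{2n}(B_{r_3})}$,
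\begin{equation}\label{1.3}
\sup_{B_{r_2}}|v|\le C\Big(\sup_{B_{r_1}}|v|+F\Big)^{\theta}
\Big(\sup_{B_{r_3}}|v|+F\Big)^{1-\theta}.
\end{equation}
\end{theorem}

\begin{remark}\label{rem1.1}
Analyticity of solutions gives such an inequality with some positive
exponent. That is not enough here: for equally spaced radii the
recursion needs $\theta>1/(1+\sqrt{1+\alpha})$, and this number
tends to $1/2$ as $\alpha\to0$.
\end{remark}

The next two theorems are the main results.

\begin{theorem}\label{thm1.2}
There are constants $A$ and $K$, depending only on the $P_j$,
$\alpha$ and $R_0$, such that the following holds. If $u\not\equiv0$
satisfies \eqref{1.2} and vanishes to infinite order at $0$, then
for all sufficiently small $r>0$
\begin{equation}\label{1.4}
M(r/2)\ge M(r)^A\qquad\text{and}\qquad M(r)\ge\exp(-r^{-K}).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm1.3}
A solution of \eqref{1.2} that vanishes on a set of positive measure
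vanishes identically in $\Omega$.
\end{theorem}

When a Carleman estimate with polynomial weights is available, the
rough bound \eqref{1.4} can be improved, as in \cite{lnw}.

\begin{theorem}\label{thm1.4}
Suppose that each $P_j$ is a power of the Laplacian. Then a solution
of \eqref{1.2} that vanishes to infinite order at a point vanishes
identically.
\end{theorem}

For general systems, $\alpha$ cannot be allowed to tend to zero even
very slowly, and strong unique continuation is false.

\begin{theorem}\label{thm1.5}
{\rm(a)} There are a first order analytic elliptic system $P$ in a
slab $\{(t,x)\in\R\times\R^2:|t|<t_*\}$ and a smooth $u$ such that
$u=0$ for $t\le0$, while for $t>0$
$$
0<|u|<e^{-e}\qquad\text{and}\qquad
|Pu|\le|u|^{1+(\log\log(1/|u|))^{-9}}.
$$
{\rm(b)} For every $\alpha>0$ there are second order elliptic
operators $P_1,P_2$ in $\R^2$ with real constant coefficients, and
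smooth complex functions $u_1,u_2\not\equiv0$ in the unit disc, such
that
$$
|P_1u_1|\le C|u_2|^{1+\alpha},\qquad|P_2u_2|\le C|u_1|^{1+\alpha},
\qquad|u_j|\le\exp(-c|x|^{-1/4}).
$$
\end{theorem}

We state three applications. The first is the nonlinear Holmgren
theorem.

\begin{corollary}\label{cor1.1}
Let $F(x,z)$ be of class $C^{1,\alpha}$ in $z$, locally uniformly in
$(x,z)$. Let $v,v_0\in C^m(\Omega)$ solve $F(x,J^mv)=0$, and suppose
that the linearization at $v_0$ is an analytic elliptic system of
order $m$. If $v=v_0$ on a set of positive measure, then $v\equiv
v_0$. Likewise, if $v$ is a $C^m$ solution on one closed side of a
$C^1$ hypersurface $S\subset\Omega$ and $J^mv=J^mv_0$ on $S$, then
$v=v_0$ near $S$.
\end{corollary}

\begin{corollary}\label{cor1.2}
Let $\mathcal W\in C^{2,\alpha}_{loc}$ be a stored energy function on
an open set of matrices. Suppose that at one matrix $G$ we have
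$D^2\mathcal W(G)(a\otimes\xi,a\otimes\xi)>0$ for all real
$a,\xi\ne0$. If $y\in C^2(\Omega)$ solves ${\rm div}\,D\mathcal
W(\nabla y)=0$ and $\nabla y=G$ on a set of positive measure, then
$y$ is affine.
\end{corollary}

\begin{corollary}\label{cor1.3}
Let $p_1,p_2>0$ with $p_1p_2>1$, and let $(u_1,u_2)\not\equiv0$ be a
$C^2$ solution in $\Omega$ of the Lane--Emden system
$$
-\Delta u_1=|u_2|^{p_1-1}u_2,\qquad-\Delta u_2=|u_1|^{p_2-1}u_1.
$$
Then $(u_1,u_2)$ does not vanish to infinite order at any point, and
the zero sets of $u_1$ and of $u_2$ have measure zero.
\end{corollary}

In Corollary~\ref{cor1.3} one exponent may be less than $1$, and no
sign or symmetry is assumed. The remaining sections contain the
proofs.

\section{Proof of Theorem \ref{thm1.1}}\label{sec2}

We write $\|\cdot\|$ for the $L^2$ norm. We use the following
standard interior estimates. Let $B\subset B'$ be concentric balls
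in a fixed compact subset of $\Omega$, with radii differing by
$t>0$. Then, for $1<p<\infty$,
\begin{align}
\|J^mv\|_{L^p(B)}&\le C\big(\|Pv\|_{L^p(B')}+t^{-m}\|v\|_{L^p(B')}\big),\label{2.1}\\
\sup_B|v|&\le C\big(t^{m-1/2}\|Pv\|_{L^{2n}(B')}+t^{-n/2}\|v\|_{L^2(B')}\big).\label{2.2}
\end{align}
The constants depend on the coefficients only through their $C^1$
norms and the ellipticity constant.

Let $\mathcal E(\Lambda)$ be the set of homogeneous operators
$P_0(D)$ of order $m$, with constant coefficients bounded by
$\Lambda$, such that $|P_0(\xi)z|\ge\Lambda^{-1}|\xi|^m|z|$ for
$\xi\in\R^n$ and $z\in{\mathbb C}^N$. For a power series
$c=\sum c_\mu x^\mu$ with matrix coefficients, put
$$
|c|_R=\sum_\mu|c_\mu|R^{|\mu|}.
$$
This norm is submultiplicative. Given $x_0$ in a fixed compact set,
a rotation $O$ and a small $\rho>0$, let $V(y)=v(x_0+\rho Oy)$, and
define $P^\rho$ by $(P^\rho V)(y)=\rho^m(Pv)(x_0+\rho Oy)$. Then
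\begin{equation}\label{2.3}
P^\rho=P_0(D)+\sum_{|\beta|\le m}G_\beta D^\beta,\qquad
P_0\in\mathcal E(\Lambda),
\end{equation}
with $\Lambda$ independent of $x_0,O,\rho$. By Cauchy's estimates,
$|G_\beta|_R\to0$ as $\rho\to0$ for each fixed $R$, uniformly in
$x_0$ and $O$.

We begin by choosing the slope of the phase as a function of the
tangential frequency $\xi'=(\xi_2,\dots,\xi_n)$. This is
H\"ormander's staircase contour, known from the construction of
fundamental solutions.

\begin{lemma}\label{lem2.1}
Let $P_0\in\mathcal E(\Lambda)$ and $0<\eta<1$. There is a Borel
function $a:\R^{n-1}\to[1,1+\eta]$ such that
$$
|P_0(\zeta)z|\ge c|\zeta|^m|z|\qquad\text{for}\quad
\zeta=(\xi_1-ia(\xi'),\xi'),\quad\xi\in\R^n,\quad z\in{\mathbb C}^N,
$$
where $c>0$ depends only on $\eta,\Lambda,n,m,N$.
\end{lemma}

\pf The matrix $Q(\zeta)=P_0(\bar\zeta)^*P_0(\zeta)$ is polynomial in
$\zeta$. Its determinant $p$ is homogeneous of degree $d=2mN$, and
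$p(\xi)\ge\Lambda^{-2N}|\xi|^d$ for real $\xi$. Write
$p(\zeta_1,\xi')=p(e_1)\prod_{j=1}^d(\zeta_1-\lambda_j(\xi'))$. At
least one of the $d+1$ numbers $1+k\eta/d$, $0\le k\le d$, has
distance at least $\eta/(2d)$ from every $-{\rm Im}\,\lambda_j(\xi')$.
Let $a(\xi')$ be the smallest such number. It is a Borel function
because the roots depend continuously on $\xi'$.

For $\zeta$ as in the statement we now have both
$$
|p(\zeta)|\ge\Lambda^{-2N}\Big(\frac{\eta}{2d}\Big)^d
\quad\text{and}\quad
|p(\zeta)|\ge\Lambda^{-2N}|\xi|^d-C(1+|\xi|)^{d-1}.
$$
Hence $|p(\zeta)|\ge c|\zeta|^d$, and Cramer's rule gives
$|Q(\zeta)^{-1}|\le C|\zeta|^{-2m}$. The lemma follows from
$z=Q(\zeta)^{-1}P_0(\bar\zeta)^*P_0(\zeta)z$. \eproof

Next we prove a Carleman estimate with two slightly different phases
and an exponentially small remainder. The variable coefficients are
handled by a norm built from moments, in the spirit of the
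Ovsyannikov--Treves proof of Holmgren's theorem \cite{tr}.

\begin{lemma}\label{lem2.2}
Let $0<\eta<1$. There are $\ell\ge10$ and $\delta,C>0$, depending
only on $\eta,\Lambda,n,m,N$, with the following property. Let
$P=P_0+\sum_{|\beta|\le m}G_\beta D^\beta$ with $P_0\in\mathcal
E(\Lambda)$ and $|G_\beta|_{e\ell}\le\delta$, and put
$$
\psi_\pm(x)=-x_1\pm\eta|x_1|-20|x|^2/\ell^2 .
$$
Then for all $\tau\ge1$ and all $v\in H^m(\R^n)$ supported in
$Z=\{|x|\le\ell,\ |x_1|\le2\}$,
\begin{equation}\label{2.4}
\|e^{\tau\psi_-}v\|\le C\|e^{\tau\psi_+}Pv\|+Ce^{-\tau}\|v\|_{H^m}.
\end{equation}
\end{lemma}

\pf In this proof the constants are independent of $\ell\ge10$,
$\delta\le1$ and $\tau$. For $f\in L^2$ supported in $Z$, let $\hat
f(\zeta)=\int e^{-ix\cdot\zeta}f\,dx$ and
$$
[f]^2=(2\pi)^{-n}\int_{\R^n}
\big|\hat f\big(\xi_1-i\tau a(\xi'/\tau),\xi'\big)\big|^2d\xi .
$$
Let $\tilde f$ be the Fourier transform of $f$ in $x'$. By
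Plancherel's theorem in $x_1$,
$$
[f]^2=(2\pi)^{1-n}\iint e^{-2\tau a(\xi'/\tau)x_1}
|\tilde f(x_1,\xi')|^2dx_1d\xi'.
$$
Put $\phi_\pm=-x_1\pm\eta|x_1|$. Since $\phi_-\le-ax_1\le\phi_+$,
Plancherel's theorem in $x'$ gives
\begin{equation}\label{2.5}
\|e^{\tau\phi_-}f\|\le[f]\le\|e^{\tau\phi_+}f\|.
\end{equation}
The points $\zeta$ that occur in the definition of $[f]$ satisfy
$|\zeta|\ge\tau$. So Lemma~\ref{lem2.1} and homogeneity give, for
$w\in H^m$ supported in $Z$,
\begin{equation}\label{2.6}
\tau^{m-|\beta|}[D^\beta w]\le C[P_0w],\qquad|\beta|\le m.
\end{equation}

Now let $R=e\ell$ and define
$$
\|f\|_*=\sup_\mu R^{-|\mu|}[x^\mu f].
$$
On $Z$ we have $R^{-|\mu|}|x^\mu|\le e^{-|\mu|}$. Moreover $\|x^\nu
f\|_*\le R^{|\nu|}\|f\|_*$ by definition. Together with \eqref{2.5},
these facts imply
\begin{equation}\label{2.7}
\|e^{\tau\phi_-}f\|\le\|f\|_*\le\|e^{\tau\phi_+}f\|,\qquad
\|cf\|_*\le|c|_R\|f\|_*.
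\end{equation}
Set $g=\exp(-20\tau|x|^2/\ell^2)$, $w=gv$, and
$$
X=\sum_{|\beta|\le m}\tau^{m-|\beta|}\|D^\beta w\|_*<\infty .
$$
We estimate the moments of low and of high order separately.

Suppose first that $|\mu|\le5\tau$. By Leibniz' rule,
$$
D^\beta(x^\mu w)-x^\mu D^\beta w=\sum_{0\ne\nu\le\beta,\ \nu\le\mu}
\binom{\beta}{\nu}\frac{\mu!}{(\mu-\nu)!}\,x^{\mu-\nu}D^{\beta-\nu}w,
$$
and $\mu!/(\mu-\nu)!\le(5\tau)^{|\nu|}$. Therefore, for $|\beta|\le m$,
\begin{align*}
&\tau^{m-|\beta|}R^{-|\mu|}\big[D^\beta(x^\mu w)-x^\mu D^\beta w\big]\\
&\qquad\le C\sum_{0\ne\nu\le\beta}(5/R)^{|\nu|}
\tau^{m-|\beta-\nu|}\|D^{\beta-\nu}w\|_*\le C\ell^{-1}X .
\end{align*}
We apply \eqref{2.6} to $x^\mu w$ and use this bound on both sides.
The result is
$$
\tau^{m-|\beta|}R^{-|\mu|}[x^\mu D^\beta w]\le C\|P_0w\|_*+C\ell^{-1}X .
$$
Suppose next that $|\mu|>5\tau$. On $Z$ we have $\phi_+\le4$ and
$|D^\nu g|\le C\tau^{|\nu|}$ for $|\nu|\le m$. Thus \eqref{2.5} gives
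$$
\tau^{m-|\beta|}R^{-|\mu|}[x^\mu D^\beta w]\le
e^{-\tau}\tau^{m-|\beta|}\|D^\beta w\|\le C\tau^me^{-\tau}\|v\|_{H^m}.
$$
Taking the supremum over $\mu$ and summing over $\beta$, we obtain
\begin{equation}\label{2.8}
X\le C\|P_0w\|_*+C\ell^{-1}X+C\tau^me^{-\tau}\|v\|_{H^m}.
\end{equation}

It remains to replace $P_0w$ by $gPv$. We have
$$
gD^\beta v=(D+40\tau x/\ell^2)^\beta w=D^\beta w+
\sum_{\nu\le\beta,\ \nu\ne\beta}\tau^{|\beta|-|\nu|}q_{\beta\nu}D^\nu w,
$$
where $q_{\beta\nu}$ is a universal polynomial in $x/\ell^2$ and
$1/(\tau\ell^2)$ with no constant term. In particular
$|q_{\beta\nu}|_R\le C/\ell$. Since $\tau\ge1$, it follows that
$$
gPv=P_0w+\sum_{|\nu|\le m}\tau^{m-|\nu|}c_\nu D^\nu w,\qquad
|c_\nu|_R\le C(\delta+\ell^{-1}).
$$
By \eqref{2.7} and \eqref{2.8},
$$
X\le C\|e^{\tau\psi_+}Pv\|+C(\delta+\ell^{-1})X
+C\tau^me^{-\tau}\|v\|_{H^m}.
$$
We fix $\ell$ and $\delta$ with $C(\delta+\ell^{-1})\le1/2$ and
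absorb the second term. As $X\ge\tau^m\|e^{\tau\psi_-}v\|$, this
proves \eqref{2.4}. \eproof

We can now prove Theorem~\ref{thm1.1}. Put
$$
\eta=\varepsilon/8,\qquad h=\log(r_3/r_1),\qquad
\vartheta=\theta+\varepsilon\in(8\eta,1),\qquad
T_i=\sup_{B_{r_i}}|v|+F.
$$
Then $r_3=r_2e^{\vartheta h}$ and $r_1=r_2e^{(\vartheta-1)h}$. Since
$T_1\le T_3$, we only need to estimate $v(x_0)$ for
$r_1\le|x_0|\le r_2$. Define $V$ and $P^\rho$ as above, with
$\rho=h|x_0|$ and $Oe_1=x_0/|x_0|$. Take $\ell$ from
Lemma~\ref{lem2.2}. By \eqref{2.3}, we can choose $h_0$ so small that
the lemma applies to $P^\rho$, that $\rho\le1$, and that
$h_0(\ell+1)^2\le2\eta$. For $|y|\le\ell+1$ we then have
$$
|x_0+\rho Oy|=|x_0|(1+2hy_1+h^2|y|^2)^{1/2}\le r_2e^{h(y_1+\eta)}.
$$
So, within $|y|\le\ell+1$, the set $\{y_1\le\vartheta-\eta\}$ is
mapped into $\overline B_{r_3}$, and the set
$\{y_1\le\vartheta-1-\eta\}$ is mapped into $\overline B_{r_1}$. On
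the first set the $L^{2n}$ norm of $P^\rho V$ is at most
$\rho^{m-1/2}F\le F$.

Choose a cut-off function $\chi$, with derivatives bounded in terms
of $\eta$, such that
\begin{gather*}
{\rm supp}\,\chi\subset Z'=\{\vartheta-1-3\eta\le y_1\le\vartheta-2\eta,\ |y|\le\ell\}\subset Z,\\
\chi=1\quad\text{on}\quad\{\vartheta-1-2\eta\le y_1\le\vartheta-3\eta,\ |y|\le\ell/2\}.
\end{gather*}
Applying \eqref{2.1} to $P^\rho$ in balls of radius $\eta$, we find
$$
\|V\|_{H^m(Z')}\le CT_3,\qquad
\|V\|_{H^m(Z'\cap\{y_1\le\vartheta-1-2\eta\})}\le CT_1 .
$$
We insert $\chi V$ in \eqref{2.4}. On all of $Z'$ we have
$\psi_+\le1-\vartheta+5\eta$. We use this for $\chi P^\rho V$, and
for the commutator terms in $\{y_1\le\vartheta-1-2\eta\}$. The other
commutator terms are supported where $y_1\ge\vartheta-3\eta$ or
$|y|\ge\ell/2$. In the first case $\psi_+\le-\vartheta+5\eta$, and in
the second case $\psi_+\le-1$. Finally, $\chi=1$ and
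$\psi_-\ge-3\eta$ on $B_\eta$. Since $\theta=\vartheta-8\eta$, we get
$$
\|V\|_{L^2(B_\eta)}\le C\big(e^{(1-\theta)\tau}T_1+e^{-\theta\tau}T_3\big),
\qquad\tau\ge1.
$$
By \eqref{2.2} and $F\le T_1$, the same bound holds for
$|V(0)|=|v(x_0)|$. If $T_1>0$, the choice $\tau=1+\log(T_3/T_1)$
gives \eqref{1.3}. If $T_1=0$, we let $\tau\to\infty$. \eproof

\section{Proof of Theorem \ref{thm1.2} and Theorem \ref{thm1.3}}\label{sec3}

Let $u$ satisfy \eqref{1.2} and put $E=\{u=0\}$. As $W$ is locally
bounded, we may assume that $\alpha\le1$. We fix $q\ge2$ with
$q\gamma_j\ge4n$ for all $j$, and we set $b=2\max_jm_j\gamma_j$.
Constants denoted by $C$ in estimates for $u$ may depend on $u$. The
first lemma bounds the right side of \eqref{1.2} in terms of $M$.

\begin{lemma}\label{lem3.1}
Suppose that $W=0$ on $\{|x|\le r_*\}$, where $0\le r_*<R_0$. Then
there is $r_0\in(r_*,R_0]$ such that $M(r_0)<1$ and, for
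$0<r<r'\le r_0$,
\begin{align}
\|W\|_{L^q(B_r)}&\le C(r'-r)^{-b/2}M(r'),\label{3.1}\\
\|P_ju_j\|_{L^{2n}(B_r)}^{\gamma_j}&\le C(r'-r)^{-b}M(r')^{1+\alpha}.\label{3.2}
\end{align}
\end{lemma}

\pf Apply \eqref{2.1} to $u_j$ with $p=q\gamma_j$, raise it to the
power $\gamma_j$, and use \eqref{1.2}. For $r\le s<s'\le r'$ this
gives
$$
\|W\|_{L^q(B_s)}\le C\Big(\sup_{B_{r_0}}W^\alpha\Big)\|W\|_{L^q(B_{s'})}
+C(s'-s)^{-b/2}M(r'),
$$
with $C$ independent of $r_0$. If $r_0$ is close to $r_*$, then
$M(r_0)<1$ and the first coefficient is at most $1/2$. The usual
iteration over radii \cite[Chapter V, Lemma 3.1]{gi} yields
\eqref{3.1}. Since $q\gamma_j/(1+\alpha)\ge2n$, H\"older's inequality
and \eqref{1.2} bound the left side of \eqref{3.2} by
$C\|W\|_{L^q(B_r)}^{1+\alpha}$. This proves \eqref{3.2}. \eproof

We shall use the following result of Vessella \cite{ve}; see also
\cite{aewz}. Suppose that $|D^\beta f|\le
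TC_1^{|\beta|}|\beta|!$ in $B_4$ for all $\beta$, and that
$E'\subset B_2$ is measurable with $|E'|\ge|B_2|/4$. Then
\begin{equation}\label{3.3}
\sup_{B_2}|f|\le C\|f\|_{L^1(E')}^\sigma T^{1-\sigma},
\end{equation}
where $C$ and $\sigma\in(0,1)$ depend only on $C_1$ and $n$.

\begin{lemma}\label{lem3.2}
Let $P$ be an analytic elliptic system, let $x_0$ lie in a fixed
compact subset of $\Omega$, and let $\rho$ be small. Suppose that
$v\in C^m(\Omega)$ vanishes on at least a quarter of $B(x_0,2\rho)$
in measure. Then, with $F=\rho^{m-1/2}\|Pv\|_{L^{2n}(B(x_0,5\rho))}$,
$$
\sup_{B(x_0,\rho)}|v|\le CF^\sigma\Big(F+\sup_{B(x_0,5\rho)}|v|\Big)^{1-\sigma}.
$$
Here $C$ and $\sigma\in(0,1)$ are independent of $v$, $x_0$ and $\rho$.
\end{lemma}

\pf We pass to $V$ and $P^\rho$, and put $T=F+\sup_{B_5}|V|$. For
small $\rho$, formula \eqref{2.3}, Plancherel's theorem and
Poincar\'e's inequality give $\|w\|_{H^m}\le C\|P^\rho w\|$ for all
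$w\in H_0^m(B_5)$. So $P^\rho H^m_0(B_5)$ is closed in $L^2(B_5)$.
Let $P^\rho V_1$, with $V_1\in H^m_0(B_5)$, be the orthogonal
projection of $P^\rho V$ onto this space. Then $\|V_1\|\le CF$.

The function $V_0=V-V_1$ solves $(P^\rho)^*P^\rho V_0=0$ in $B_5$.
This is a square system which is elliptic and analytic uniformly in
$x_0$ and $\rho$. By the interior analytic estimates \cite{mn},
$|D^\beta V_0|\le C^{|\beta|+1}|\beta|!\,T$ in $B_4$. On the zero set
of $V$ we have $V_0=-V_1$. Hence \eqref{3.3} gives
$\sup_{B_2}|V_0|\le CF^\sigma T^{1-\sigma}$. As $F\le T$, the same
bound holds for $\|V\|_{L^2(B_2)}$, and \eqref{2.2} finishes the
proof. \eproof

From now on $\sigma$ is the smallest of these exponents for
$P_1,\dots,P_L$. The next lemma passes from a large zero set to
vanishing of infinite order. For Schr\"odinger operators this step
appears in \cite{fg}.

\begin{lemma}\label{lem3.3}
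Let $\Gamma\subset\Omega$ be compact. Suppose that $|E\cap
B(x,\rho)|\ge|B(x,\rho)|/4$ for all $x\in\Gamma$ and
$0<\rho\le\rho_0$. Then $W=0$ on $\Gamma$, and
$\sup_{B(x,\rho)}U=O(\rho^k)$ for every $k$, uniformly in
$x\in\Gamma$.
\end{lemma}

\pf The gradient of a $C^1$ function vanishes almost everywhere on
its zero set. So $W=0$ almost everywhere on $E$, and by continuity
$W=0$ on $\Gamma$. For $x\in\Gamma$ put
$$
\omega(\rho)=\rho^{-n/q}\|W\|_{L^q(B(x,\rho))},\qquad
\delta(\rho)=\sup_{B(x,10\rho)}W^\alpha .
$$
Then $\delta(\rho)\to0$ uniformly on $\Gamma$, and we take $\rho$ so
small that $\delta(\rho)\le1$. Morrey's inequality, together with
$J^{m_j}u_j(x)=0$, gives
\begin{equation}\label{3.4}
\sup_{B(x,10\rho)}|u_j|\le C\rho^{m_j}\omega(10\rho)^{1/\gamma_j}.
\end{equation}
By \eqref{1.2}, for $p=q\gamma_j$ and hence also for $p=2n$,
\begin{equation}\label{3.5}
\rho^{-n/p}\|P_ju_j\|_{L^p(B(x,10\rho))}\le
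C\big(\delta(\rho)\omega(10\rho)\big)^{1/\gamma_j}.
\end{equation}
Lemma~\ref{lem3.2}, with $2\rho$ in place of $\rho$, now shows that
$$
\sup_{B(x,2\rho)}|u_j|\le C\rho^{m_j}
\big(\delta(\rho)^\sigma\omega(10\rho)\big)^{1/\gamma_j}.
$$
Inserting this and \eqref{3.5} in \eqref{2.1}, with $p=q\gamma_j$, we
obtain $\omega(\rho)\le C\delta(\rho)^\sigma\omega(10\rho)$. For
small $\rho$ the coefficient is below $10^{-k}$. Thus
$\omega(\rho)=O(\rho^k)$, and \eqref{3.4} gives the claim. \eproof

We come to the recursion, which is the central step.

\begin{lemma}\label{lem3.4}
Let $0\le r_*<R_0$. Suppose that $W=0$ on $\{|x|\le r_*\}$, that
$M(r)>0$ for $r>r_*$, and that $M(r)=O((r-r_*)^k)$ as $r\downarrow
r_*$ for every $k$. Then $r_*=0$, and \eqref{1.4} holds for small
$r$, with $A$ and $K$ depending only on the $P_j$, $\alpha$ and $R_0$.
\end{lemma}

\pf Put $\kappa=\sqrt{1+\alpha}$ and $\lambda=\kappa^{1/3}$, and fix
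$\theta$ with
$$
\frac1{1+\kappa}<\theta<\frac1{1+\lambda^2}.
$$
The first inequality says that $1+\alpha\theta>\kappa$. We apply
Theorem~\ref{thm1.1} to each $u_j$, with
$\varepsilon=(1+\lambda^2)^{-1}-\theta$ and with the radii
$re^{-\lambda h}$, $r$, $re^{h/\lambda}$. This is allowed for
$0<h\le h_1$, where $h_1\le1$ depends only on the $P_j$, $\alpha$ and
$R_0$. We estimate $F$ by \eqref{3.2} with $r'=re^h$, noting that
$re^h-re^{h/\lambda}\ge(1-1/\lambda)rh$. After raising the result to
the power $\gamma_j$ and taking the maximum over $j$, we have
\begin{equation}\label{3.6}
M(r)\le C(rh)^{-b}\big(M(re^{-\lambda h})+M(re^h)^{1+\alpha}\big)^\theta
M(re^h)^{1-\theta}
\end{equation}
whenever $0<h\le h_1$ and $re^h\le r_0$.

The function $M$ is continuous and nondecreasing. For large $k$ we
can therefore choose $s_k\in(r_*,r_0)$ with
$M(s_k)=\exp(-\kappa^k)$. These radii decrease strictly to $r_*$.
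Since $M$ vanishes to infinite order at $r_*$,
\begin{equation}\label{3.7}
\log(s_k-r_*)=o(\kappa^k),\qquad\text{and hence}\qquad\log s_k=o(\kappa^k).
\end{equation}
Define the truncated gaps
$$
g_k=\min\{\log(s_k/s_{k+1}),\,h_1\}.
$$
We claim that, with $c=(1+\alpha\theta-\kappa)/(2b)>0$ and for all
large $k$,
\begin{equation}\label{3.8}
g_k>\exp(-c\kappa^k)\quad\Longrightarrow\quad
g_{k+1}\ge\min\{\lambda g_k,h_1\}.
\end{equation}
Indeed, suppose that the conclusion fails. Then
$\log(s_{k+1}/s_{k+2})<\lambda g_k$. Take $r=s_{k+1}$ and $h=g_k$ in
\eqref{3.6}. We have
$$
M(re^h)\le M(s_k),\qquad
M(re^{-\lambda h})\le M(s_{k+2})=M(s_k)^{1+\alpha},
$$
and consequently
$$
\exp(-\kappa^{k+1})\le C(s_{k+1}g_k)^{-b}\exp\big(-(1+\alpha\theta)\kappa^k\big).
$$
This means that $g_k\le Cs_{k+1}^{-1}\exp(-2c\kappa^k)$. By
\eqref{3.7}, the right side is at most $\exp(-c\kappa^k)$ for large
$k$, which proves \eqref{3.8}.

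The hypothesis of \eqref{3.8} holds for infinitely many $k$.
Otherwise we would have $\log(s_k/s_{k+1})\le\exp(-c\kappa^k)$ for
all large $k$, and so
$$
s_k-r_*=\sum_{i\ge k}(s_i-s_{i+1})\le r_0\sum_{i\ge k}\exp(-c\kappa^i)
\le C\exp(-c\kappa^k),
$$
contrary to \eqref{3.7}. Once this hypothesis holds for one large
$k$, we have $g_{k+1}\ge g_k$, so it also holds for $k+1$. By
induction, the gaps grow by a factor of at least $\lambda>1$ until
they reach $h_1$, and then they stay there. Thus
\begin{equation}\label{3.9}
s_{k+1}\le e^{-h_1}s_k\qquad\text{for all large }k.
\end{equation}

In particular $r_*=0$. Let $I$ be the smallest integer with
$Ih_1\ge\log2$, and let $s_{k+1}<r\le s_k$ with $k$ large. Then
$r/2\ge s_{k+1+I}$, and so
$$
M(r/2)\ge M(s_k)^{\kappa^{I+1}}\ge M(r)^{A},\qquad A=\kappa^{I+1}.
$$
Moreover \eqref{3.9} gives $r\le Ce^{-kh_1}$. Therefore
$$
M(r)\ge\exp(-\kappa^{k+1})\ge\exp\big(-Cr^{-(\log\kappa)/h_1}\big),
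$$
and we may take $K=1+(\log\kappa)/h_1$. \eproof

We now prove Theorem~\ref{thm1.2}. We first show that $E$ has empty
interior if $u\not\equiv0$. Suppose it does not. As $\Omega$ is
connected, the interior of $E$ has a boundary point in $\Omega$. Take
an interior point of $E$ close to it, and use this point temporarily
as the origin. The largest ball $B_{r_*}\subset E$ then satisfies
$0<r_*<R_0$, for a suitable $R_0$ with $\overline
B_{R_0}\subset\Omega$. We have $W=0$ on $\overline B_{r_*}$ and
$M(r)>0$ for $r>r_*$. Lemma~\ref{lem3.3} applies to
$\Gamma=\partial B_{r_*}$ and gives $M(r)=O((r-r_*)^k)$ for every
$k$. By Lemma~\ref{lem3.4} we get $r_*=0$, a contradiction.

Return to the original origin, and let $u\not\equiv0$ vanish to
infinite order there. Then $W(0)=0$ by Taylor's formula, and we have
just seen that $M(r)>0$ for $r>0$. Lemma~\ref{lem3.4} with $r_*=0$
proves Theorem~\ref{thm1.2}. \eproof

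To prove Theorem~\ref{thm1.3}, suppose that $|E|>0$ and
$u\not\equiv0$. We take a density point of $E$ as the origin. By
Lemma~\ref{lem3.3}, $u$ vanishes to infinite order at $0$, so
\eqref{1.4} holds. Fix an integer $I$ with
$(1+\alpha\sigma/2)^I>A$, and put $\rho=r/(12I)$. Since
$|B_r\setminus E|=o(r^n)$, the set $E$ fills at least a quarter of
every ball $B(x,2\rho)\subset B_r$ when $r$ is small.

Let $r/2\le s\le r-6\rho$. We apply Lemma~\ref{lem3.2} to each $u_j$
at all points of $\overline B_s$, and we use \eqref{3.2} with the
radii $s+5\rho$ and $s+6\rho$. This gives
$$
M(s)\le C\rho^{-b}M(s+6\rho)^{1+\alpha\sigma}\le
M(s+6\rho)^{1+\alpha\sigma/2}.
$$
The last step holds for small $r$, because
$\rho^{-b}M(r)^{\alpha\sigma/2}\to0$. Using this inequality $I$
times, and recalling that $0<M(r)<1$, we arrive at
$$
M(r/2)\le M(r)^{(1+\alpha\sigma/2)^I}<M(r)^A .
$$
This contradicts \eqref{1.4}. \eproof

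\section{Proof of Theorem \ref{thm1.4} and the corollaries}\label{sec4}

Suppose that $u\not\equiv0$ vanishes to infinite order at $0$. As
before we take $\alpha\le1$. Choose $r_0\le1$ so that
Lemma~\ref{lem3.1} and \eqref{1.4} hold for all radii up to $r_0$.
We use the estimate of Regbaoui \cite[Lemma 2.1]{re}, which is also
the one used in \cite[Section 3]{lnw}. It implies that
$$
\big\||x|^{-s-n/2}v\big\|\le C\big\||x|^{-s+2-n/2}\Delta v\big\|,
\qquad v\in C_0^\infty(\R^n\setminus\{0\}),\quad s\in{\mathbb N}+\tfrac12,
$$
with $C$ depending only on $n$. Iterating it, we find for large such
$s$, and for $v$ supported in the unit ball,
\begin{equation}\label{4.1}
\big\||x|^{-s-n/2}v\big\|\le C\big\||x|^{-s-n/2}P_jv\big\|.
\end{equation}
Let $\chi\in C_0^\infty(B_{r_0/2})$ be equal to $1$ on $B_{r_0/4}$.
By \eqref{3.1}, $\|J^{m_j}u_j\|_{L^2(B_r)}=O(r^k)$ for every $k$.
Cutting off near $0$ and mollifying, we see that \eqref{4.1} holds
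for $v=\chi u_j$.

For large $\tau$ define
$$
S=\max_{0<r\le r_0}r^{-\tau}M(r)^{1+\alpha/2},
$$
and let $r_\tau$ be a point where the maximum is attained. Since
$M(r)>0$ for all $r>0$, we have $S^{1/\tau}\to\infty$, and hence
$r_\tau\to0$, as $\tau\to\infty$. Comparing $r_\tau$ with $r_\tau/2$
gives $2^\tau M(r_\tau/2)^{1+\alpha/2}\le1$. By \eqref{1.4}, it
follows that
\begin{equation}\label{4.2}
M(r_\tau)^{2A}\le2^{-\tau}.
\end{equation}

We now derive a lower bound for $M(r_\tau)$ that contradicts
\eqref{4.2}. Fix $0<\varepsilon<1/10$. The constants below may depend
on $\varepsilon$ but not on $\tau$. Choose $\tau_j\in{\mathbb
N}+\frac12$ with $\tau/\gamma_j\le\tau_j\le\tau/\gamma_j+1$. For
$r\le r_0$, let $\mathcal A_r=\{re^{-2\varepsilon}\le|x|\le
re^{-\varepsilon}\}$. By \eqref{3.2}, with a fixed number $b'$,
$$
\big\||x|^{-\tau_j-n/2}P_ju_j\big\|^{\gamma_j}_{L^2(\mathcal A_r)}
\le Ce^{2\varepsilon\tau}r^{-\tau-b'}M(r)^{1+\alpha}
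\le Ce^{2\varepsilon\tau}rS .
$$
The last step uses $M(r)^{\alpha/2}=O(r^{b'+1})$. We add these norms
over $r=r_0e^{-i\varepsilon}$, $i=0,1,\dots$, and apply \eqref{4.1}
to $\chi u_j$ with $s=\tau_j$. The terms with derivatives of $\chi$
are at most $C^\tau$, which is less than $S^{1/\gamma_j}$ for large
$\tau$. Hence
$$
\|u_j\|_{L^2(B_r)}^{\gamma_j}\le Ce^{2\varepsilon\tau}r^\tau S,
\qquad r\le r_0/4.
$$
Take $r=r_\tau e^\varepsilon$. Using also \eqref{3.2} with
$r'=r_\tau e^{2\varepsilon}$, and the definition of $S$, we get
$$
\|u_j\|_{L^2(B_r)}^{\gamma_j}+\|P_ju_j\|_{L^{2n}(B_r)}^{\gamma_j}
\le Cr_\tau^{-b}e^{3\varepsilon\tau}M(r_\tau)^{1+\alpha/2}.
$$
So \eqref{2.2} gives, with a fixed number $b''$ and for large $\tau$,
$$
M(r_\tau)\le Cr_\tau^{-b''}e^{3\varepsilon\tau}M(r_\tau)^{1+\alpha/2}
\le e^{3\varepsilon\tau}M(r_\tau)^{1+\alpha/4}.
$$
Thus $M(r_\tau)\ge e^{-12\varepsilon\tau/\alpha}$. This contradicts
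\eqref{4.2} if $24A\varepsilon<\alpha\log2$, and
Theorem~\ref{thm1.4} is proved. \eproof

\noindent{\bf Proof of Corollary \ref{cor1.1}.} Let $u=v-v_0$, and
let $P$ be the linearization at $v_0$. On a compact set, Taylor's
formula gives \eqref{1.1} at the points where $|J^mu|$ is small. At
the other points \eqref{1.1} follows from $|Pu|\le C|J^mu|$. So
Theorem~\ref{thm1.3} applies. For the Cauchy problem we extend $u$ by
zero across $S$. The extension is $C^m$ and satisfies \eqref{1.1}
near each point of $S$. \eproof

\noindent{\bf Proof of Corollary \ref{cor1.2}.} Let $u=\nabla y-G$,
and let $c_{ijkl}$ be the entries of $D^2\mathcal W(G)$. Define the
first order system
$$
Pu=\Big(\Big(\sum_{j,k,l}c_{ijkl}D_ju_{kl}\Big)_i,\
\big(D_ju_{kl}-D_lu_{kj}\big)_{j,k,l}\Big).
$$
Suppose that a matrix lies in the kernel of the symbol at a real
$\xi\ne0$. By the second group of equations it has the form
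$a\otimes\xi$. By the first group and the positivity assumption,
$a=0$. So $P$ is elliptic. The equilibrium equations give $|Pu|\le
C|u|^\alpha|\nabla u|$ locally, and Theorem~\ref{thm1.3} shows that
$u\equiv0$. \eproof

\noindent{\bf Proof of Corollary \ref{cor1.3}.} The system implies
\eqref{1.2} with $P_1=P_2=\Delta$, $\gamma_1=\sqrt{p_2}$,
$\gamma_2=\sqrt{p_1}$ and $1+\alpha=\sqrt{p_1p_2}$. So the first
assertion follows from Theorem~\ref{thm1.4}. Almost everywhere on
$\{u_1=0\}$ we have $\Delta u_1=0$, and hence $u_2=0$. The same holds
with the indices exchanged. The second assertion therefore follows
from Theorem~\ref{thm1.3}. \eproof

\section{Proof of Theorem \ref{thm1.5}}\label{sec5}

For part (a) we glue exact solutions of increasing frequency,
following the scheme of Pli\'s \cite{pl}. Let $\mathcal
D_j=-i\partial/\partial x_j$ and
$$
H(\xi)=\begin{pmatrix}\xi_1&\xi_2\\ \xi_2&-\xi_1\end{pmatrix}.
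$$
For ${\mathbb C}^2$ valued functions $v,w$ define
$$
Q(v,w)=\Big(\partial_tv-H(\mathcal D)v-\tfrac12\mathcal D_1w,\ \
\partial_tw-H(\mathcal D)w-\tfrac12(\mathcal D_2-t\mathcal D_1)v\Big).
$$
Let $\xi_0$ be the variable dual to $t$. The matrix $i\xi_0-H(\xi)$
is $|(\xi_0,\xi)|$ times a unitary matrix. The off-diagonal part of
the symbol has norm at most $|\xi|/\sqrt2$ for $|t|\le1$. So $Q$ is
elliptic there, and we take $P={\rm diag}(Q,Q)$.

For $k\ge k_0$, with $k_0$ large, put
$$
t_k=k^{-1/3},\qquad I_k=[t_{k+1},t_k],\qquad\lambda_k=\exp(k^{1/4}),
\qquad\xi^k=2\lambda_k(1,t_{k-1}).
$$
The length of $I_k$ is comparable to $k^{-4/3}$. Let $z_k$ be a unit
vector with $H(\xi^k)z_k=|\xi^k|z_k$. Let $f_k(t)={\rm
Ai}(\lambda_k^{2/3}(t_{k-1}-t))$, where Ai is the Airy function.
Since $f_k''=\lambda_k^2(t_{k-1}-t)f_k$, the function
$$
V_k=\exp\big(c_k+|\xi^k|t+i\xi^k\cdot x\big)\,
\big(f_kz_k,\ \lambda_k^{-1}f_k'z_k\big)
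$$
satisfies $QV_k=0$. For $0\le t\le t_{k-1}$ set
$$
\varphi_k(t)=c_k+|\xi^k|t-\tfrac23\lambda_k(t_{k-1}-t)^{3/2}.
$$
We determine the real constants $c_k$ by $\varphi_{k_0}(t_{k_0})=0$
and $\varphi_{k+1}(t_{k+1})=\varphi_k(t_{k+1})$. Note that
$$
\varphi_k'=\lambda_k\big(2(1+t_{k-1}^2)^{1/2}+(t_{k-1}-t)^{1/2}\big)
\in[2\lambda_k,4\lambda_k].
$$
Integrating over the intervals $I_{k_0},\dots,I_k$, we find for $k>k_0$
\begin{equation}\label{5.1}
-4\lambda_k\le\varphi_k\le-c\lambda_kk^{-4/3}\qquad\text{on }I_k.
\end{equation}
On $I_{k+1}\cup I_k$ we have
\begin{align*}
\varphi_k'-\varphi_{k+1}'&\ge\lambda_k\big((t_{k-1}-t)^{1/2}-(t_k-t)^{1/2}\big)
-4(\lambda_{k+1}-\lambda_k)\\
&\ge\lambda_k(ck^{-2/3}-Ck^{-3/4}).
\end{align*}
Since $k_0$ is large, it follows that on $I_k$
\begin{equation}\label{5.2}
\varphi_k-\varphi_{k+1}\ge c\lambda_kk^{-2/3}(t-t_{k+1}),\qquad
\varphi_k-\varphi_{k-1}\ge c\lambda_kk^{-2/3}(t_k-t).
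\end{equation}

Let $\chi_k(t)$ be a cut-off function equal to $1$ on $I_k$ and on
the adjacent fifth of each of $I_{k-1}$ and $I_{k+1}$. Let it vanish
beyond the adjacent two fifths of these intervals, and let its $i$th
derivative be $O(k^{4i/3})$. Define
$$
u=\Big(\sum_{k\ {\rm even}}\chi_kV_k,\ \sum_{k\ {\rm odd}}\chi_kV_k\Big)
\quad\text{for }t>0,\qquad u=0\quad\text{for }t\le0 .
$$
The terms within each sum have disjoint supports. For $s\ge1$, the
numbers ${\rm Ai}(s)$ and $|{\rm Ai}'(s)|$ are comparable to
$s^{-1/4}\exp(-\frac23s^{3/2})$ and $s^{1/4}\exp(-\frac23s^{3/2})$,
respectively. Hence $|V_k|=\exp(\varphi_k+O(k^{1/4}))$ on the support
of $\chi_k$, and each derivative of $\chi_kV_k$ has an upper bound of
the same form. By \eqref{5.1} and \eqref{5.2}, $u$ is smooth across
$t=0$, and $|u|=\exp(\varphi_k+O(k^{1/4}))$ on $I_k$. In particular,
on $I_k$,
\begin{equation}\label{5.3}
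\log(1/|u|)\le5\lambda_k,\qquad\log\log(1/|u|)=k^{1/4}+O(\log k).
\end{equation}

On $I_k$ the only nonzero terms of $Pu$ are
$\chi_{k\pm1}'V_{k\pm1}$. They are supported at distance at least
$|I_k|/5$ from the endpoints of $I_k$. So \eqref{5.2} gives, for
large $k$,
$$
|Pu|\le|u|\exp(-c\lambda_kk^{-2})\qquad\text{on }I_k.
$$
By \eqref{5.3}, $\log(1/|u|)\,(\log\log(1/|u|))^{-9}\le
C\lambda_kk^{-9/4}$, which is less than $c\lambda_kk^{-2}$ for large
$k$. This proves (a) for small $t_*$.

Part (b) uses two different conformal structures, as does Alinhac's
counterexample \cite{al}. Let $a=16(1+\alpha)^4$ and
$$
P_1=a^2D_1^2+D_2^2,\qquad P_2=D_1^2+a^2D_2^2 .
$$
Let $f(z)=\exp(-z^{-1/4})$, with the principal branch of the power.
Then
$$
\exp(-|z|^{-1/4})\le|f(z)|\le\exp(-2^{-1/2}|z|^{-1/4}).
$$
Take $0\le\chi\le1$ smooth and homogeneous of degree $0$ in
$\R^2\setminus\{0\}$. Let it vanish near the negative $x_1$ axis and
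be equal to $1$ outside the sector
$\Sigma=\{x_1<0,\ a|x_2|<|x_1|\}$. Put
$$
u_1(x)=\chi(x)f(x_1+iax_2),\qquad u_2(x_1,x_2)=u_1(x_2,x_1).
$$
Both functions extend smoothly to the origin and are bounded by
$\exp(-c|x|^{-1/4})$. Outside $\Sigma$ we have $P_1u_1=0$. In
$\Sigma$ we have $|x_1+iax_2|\le\sqrt2|x_1|$, $|x_2+iax_1|\ge a|x_1|$
and $\chi(x_2,x_1)=1$. Therefore, in $\Sigma\cap B_1$,
$$
|P_1u_1|\le C|x_1|^{-3}\exp(-2^{-5/8}|x_1|^{-1/4})
\le C\exp(-\tfrac12|x_1|^{-1/4})\le C|u_2|^{1+\alpha}.
$$
The inequality for $P_2u_2$ follows by symmetry. \eproof

\end{document}
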